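\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\CC}{\mathbf{C}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
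\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Morita rigidity for group algebras of cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group whose group algebra in characteristic zero is Morita equivalent to that of a superrigid cocompact lattice is itself a cocompact lattice.
With one family of possible exceptions, the two lattices act on the same symmetric space. Their commensurability class is determined up to finitely many choices, and uniquely when the Dynkin diagram has no symmetries.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}

Fix a field~$k$ of characteristic zero, and a nontrivial connected semisimple Lie group~$\cG$ with trivial centre and no compact factors.
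Let~$X$ be the symmetric space of~$\cG$, with the Killing metric, and let~$\Gamma \subset \cG$ be an irreducible lattice.
The isomorphism problem for group algebras, which goes back to~\cite{Higman}, asks for the groups~$\Lambda$ such that
\[
k[\Lambda] \cong k[\Gamma].
\]
For lattices, this is the algebraic counterpart of Connes' rigidity problem for group von Neumann algebras~\cite{Connes}.
There are two classical equivalence relations for which the class of higher rank lattices is known to be rigid: a group that is quasi-isometric to a cocompact one~\cite{KL}, or measure equivalent to one in a simple Lie group~\cite{Furman}, is a lattice in the same Lie group, up to finite groups.
In this paper, we prove that the group algebra has the same property in the cocompact case, and that it also controls the commensurability class.

\begin{thm}\label{main theorem}
Suppose that:
\begin{enumerate}
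\item $\Gamma$ is cocompact;
\item $X$ is not a real or complex hyperbolic space; and
\item $\cG$ is not a power of $\SO_{2n+1}(\bC)$ or of $\PSp_{2n}(\bC)$ with $n \geq 3$.
\end{enumerate}
Let~$\Lambda$ be any group such that the $k$-algebras $k[\Lambda]$ and $k[\Gamma]$ are Morita equivalent.
Then~$\Lambda$ is isomorphic to an irreducible cocompact lattice in~$\Isom(X)$.
The groups~$\Lambda$ with this property form finitely many commensurability classes.
They are all commensurable to~$\Gamma$ if the simple factors of~$\cG$ have type $A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or~$G_2$.
\end{thm}

In other words, the abelian category of $k$-linear representations of~$\Gamma$ remembers~$X$, without any help from the tensor product.
Assumption~(2) holds whenever~$\Gamma$ has property~(T).
If Assumption~(3) is dropped, the only change is that~$\Lambda$ might instead act on the symmetric space obtained by exchanging $\SO_{2n+1}(\bC)$ with $\PSp_{2n}(\bC)$, and there are still finitely many commensurability classes; see Theorem~\ref{precise theorem}.

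\begin{cor}\label{finite to one}
Suppose that Assumptions~(1) and~(2) hold, and that~$\Gamma$ is torsion-free with nonzero Euler characteristic.
Then only finitely many isomorphism classes of groups~$\Lambda$ satisfy $k[\Lambda] \cong k[\Gamma]$, and they are lattices in $\Isom(X)$ of the same covolume as~$\Gamma$.
\end{cor}

\begin{rmk}
The usual approach to the isomorphism problem for a torsion-free group is to show that all units of its group algebra are trivial.
This works for rank one lattices of large injectivity radius~\cite{Delzant}.
However, it fails for general torsion-free groups~\cite{Gardam}, and higher rank lattices are not left-orderable~\cite{DH}.
To our knowledge, Theorem~\ref{main theorem} is new for every lattice of higher rank, even when the two algebras are isomorphic.
For von Neumann algebras, \cite{CH} distinguishes lattices in $\Sp(n,1)$ for different values of~$n$, while the superrigidity theorems of~\cite{IPV, CIOS} concern wreath products and their generalizations.
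Note also that the profinite completion of~$\Gamma$ does not determine~$X$, by~\cite{Aka}.
\end{rmk}

Here is an outline of the proof.
A Morita equivalence is given by finite matrices over the group algebra, and we extract three consequences from this finiteness.
\begin{itemize}
\item Denominators are bounded. Combined with tensor powers on the side of~$\Lambda$, this shows that all finite-dimensional representations of~$\Lambda$ are integral.
\item The equivalence can be reduced modulo a prime. As a result, a sequence of algebraic representations of one group corresponds to a sequence of representations of the other group whose Zariski closures have boundedly many components.
\item For every $\ell \in \Lambda$ there is a finitely supported function $a$ on~$\Gamma$ such that
\begin{equation}\label{intro trace}
\tr(\ell \mid V) = \sum_{\gamma \in \Gamma} a(\gamma) \tr(\gamma \mid U)
\end{equation}
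whenever~$V$ corresponds to~$U$.
\end{itemize}
We have no control over which representation corresponds to which.
To get around this, we let~$V$ run through the sections of powers of the anticanonical bundle of a flag variety, and we regard~\eqref{intro trace} as an $S$-unit equation with small coefficients and infinitely many solutions.
A theorem of Evertse then produces a multiplicative relation between the eigenvalues of~$\ell$ and those of a single element of~$\Gamma$.

Relations of this kind are the subject of the theory of weak commensurability of Prasad and Rapinchuk~\cite{PR03, PR09}, from which we borrow the use of generic elements and of isogenies between maximal tori.
The outcome is an embedding of~$\Lambda$ in an arithmetic group whose symmetric space has the same dimension as~$X$.
Finally, we use $\Ext$ groups: the top degree shows that the embedding has finite index, and degree two separates types~$B$ and~$C$.

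\begin{rmk}
We do not prove that $\Lambda \cong \Gamma$, and we make no claim about von Neumann algebras.
When~$\Gamma$ is not cocompact, we still embed~$\Lambda$ as a Zariski dense subgroup of an arithmetic group (Theorem~\ref{embedding theorem}), but we do not know that the index is finite.
\end{rmk}

\subsection{Notation and preliminaries.}
Fix an algebraic closure $\Qbar \subset \bC$ of~$\bQ$, and write $\Gal_L := \Gal(\Qbar/L)$ for a number field~$L$.
Unless otherwise specified, a \emph{representation} is finite-dimensional over~$\Qbar$.
If~$E$ is an abelian group, we put $E_\bQ := E \otimes \bQ$.
Two groups are commensurable if they have isomorphic subgroups of finite index.

Let~$H$ be a connected semisimple group over a number field~$F$, and let $T \subset H$ be a maximal $F$-torus.
We say that~$T$ is \emph{maximally split} at a place~$v$ if it contains a maximal $F_v$-split torus of~$H$.
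An element of~$T$ is \emph{regular} if no root is trivial on it.
If~$H$ splits over~$L$, then~$\Gal_L$ acts on $X^*(T)$ through the Weyl group.

\subsubsection{Arithmeticity and superrigidity.}\label{superrigidity}
Assumption~(2) of Theorem~\ref{main theorem} is in force throughout the paper.
It implies the following two statements, by~\cite{Margulis, Corlette, GS}; see also~\cite[Chapter~16]{Morris}.
\begin{enumerate}
\item[(A)] There are a number field~$F$ and an absolutely simple adjoint $F$-group~$G$ such that, for $\GG := \Res_{F/\bQ}G$, the group $\GG(\bR)^\circ$ is the product of~$\cG$ and a compact group, and~$\Gamma$ is the isomorphic image of a Zariski dense arithmetic subgroup of $\GG(\bQ)$.
\item[(S)] Let $\widetilde\GG$ be the simply connected cover of~$\GG$. Every representation of~$\Gamma$ agrees, on some arithmetic subgroup of $\widetilde\GG(\bQ)$, with an algebraic representation of~$\widetilde\GG$.
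\end{enumerate}
We regard~$\Gamma$ as a subgroup of $\GG(\bQ)$. It is finitely generated.

\subsubsection{Sums of $S$-units.}
Let~$L$ be a number field and let~$S$ be a finite set of places containing the infinite ones.
Let $\|\cdot\|_v$ be the normalized absolute values, and let $H(x) = \prod_v \max_i \|x_i\|_v$ be the height on~$\mathbb{P}^n(L)$.
By~\cite[Theorem~1]{Evertse}, only finitely many $x \in \mathbb{P}^n(L)$ admit $S$-integral coordinates such that $x_0 + \cdots + x_n = 0$, no proper nonempty subsum vanishes, and
\begin{equation}\label{Evertse}
\prod_{v \in S}\prod_{i}\|x_i\|_v \leq H(x)^{1/2}.
\end{equation}
We need the following consequence, which is in the spirit of~\cite{Laurent}.

\begin{lemma}\label{unit equation}
Let $b_1, \ldots, b_s$, $\beta_1, \ldots, \beta_s$ and $c_1, \ldots, c_r$ be elements of $\Qbar^\times$, such that $\beta_1/\beta_t$ is not a root of unity for $t \neq 1$.
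Let $E_1, \ldots, E_r \subset \Qbar^\times$ be finitely generated subgroups, and let $C > 0$.
Suppose that for every $j \geq 2$ we have
\[
\sum_{t=1}^s b_t\beta_t^j = \sum_{i=1}^r c_i\, n_{ij}\, u_{ij}
\]
for some $u_{ij} \in E_i$ and some integers $n_{ij}$ with $|n_{ij}| \leq j^C$.
Then a positive power of~$\beta_1$ lies in one of the~$E_i$.
\end{lemma}
\begin{proof}
Choose~$L$ and~$S$ so that the group~$E$ of $S$-units contains all $b_t$, $\beta_t$, $c_i$ and~$E_i$.
By Dirichlet's theorem, the logarithmic height~$h$ extends to a norm on $E \otimes \bR$.

Fix~$j$, move all terms to one side, discard those that are zero, and partition the rest into minimal vanishing subsums.
Let~$x$ be the projective point whose coordinates are the terms of the subsum containing $b_1\beta_1^j$.
The left-hand side of~\eqref{Evertse} is $j^{O(1)}$.
Thus either~$x$ lies in a finite set independent of~$j$, or $H(x) \leq j^{O(1)}$.
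In both cases, the ratio of any two coordinates of~$x$ has logarithmic height $O(\log j)$.

For $t \neq 1$ the height of $(\beta_1/\beta_t)^j$ grows linearly, and so $b_t\beta_t^j$ does not occur in the subsum once~$j$ is large.
Hence there is an index~$i$ such that $h(\beta_1^j/u_{ij}) = O(\log j)$ for infinitely many~$j$.
Dividing by~$j$, we find that~$\beta_1$ has distance zero from the subspace $E_i \otimes \bR$.
It therefore lies in $(E_i \otimes \bR) \cap E_\bQ = (E_i)_\bQ$.
\end{proof}

\section{Representations of reductive groups.}

\subsection{Characters.}
Let~$\DD$ be a linear algebraic group over~$\Qbar$ whose identity component~$\DD^\circ$ is semisimple.
For $\delta \in \DD(\Qbar)$, let $E(\delta) \subset \Qbar^\times$ be the group generated by the eigenvalues of~$\delta$ in all algebraic representations of~$\DD$.
It is generated by the eigenvalues in one faithful representation, hence it is finitely generated.
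The next lemma replaces the Weyl character formula for elements that are singular, or lie outside~$\DD^\circ$.

\begin{lemma}\label{character formula}
For every $\delta \in \DD(\Qbar)$ there are $c \in \Qbar^\times$ and $r, C \geq 1$ with the following property.
If~$U$ is an irreducible algebraic representation of~$\DD$, then
\[
\tr(\delta \mid U) = c\sum_{i=1}^r n_iu_i
\]
for some $u_i \in E(\delta)$ and some integers~$n_i$ with $|n_i| \leq (C + \dim U)^C$.
\end{lemma}
\begin{proof}
We may replace~$\delta$ by its semisimple part.
By~\cite[Theorem~7.5]{Steinberg}, it then normalizes a Borel subgroup $B \subset \DD^\circ$ and a maximal torus $T \subset B$.
Let~$\mathfrak{n}$ be the Lie algebra of the unipotent radical of~$B$.
Let $\nu : \mathbb{G}_m \to T$ be the sum of the positive coroots, which commutes with~$\delta$.
The Euler characteristic of the complex $\wedge^\bullet \mathfrak{n} \otimes U$ gives an identity of Laurent polynomials
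\begin{equation}\label{Euler}
P(z)\tr(\delta\nu(z) \mid U) = \sum_q (-1)^q \tr(\delta\nu(z) \mid H_q(\mathfrak{n}, U)),
\end{equation}
where $P(z) := \det(1-\delta\nu(z) \mid \mathfrak{n})$.
Note that~$P$ is independent of~$U$, and that $P(0) = 1$.

The restriction of~$U$ to~$\DD^\circ$ has length at most $|\pi_0(\DD)|$.
By Kostant's theorem~\cite{Kostant}, the $\mathfrak{n}$-homology of an irreducible representation of~$\DD^\circ$ has total dimension equal to the order of the Weyl group~$W$.
So the right-hand side of~\eqref{Euler} is a sum of at most $r := |W||\pi_0(\DD)|$ terms $\pm u_iz^{m_i}$, where $u_i$ is an eigenvalue of~$\delta$ and $m_i$ is a weight of~$\nu$ on $\wedge^\bullet\Lie(\DD) \otimes U$.
Since~$\nu$ is the diagonal cocharacter of a principal~$\SL_2$, its weights on~$U$ are less than $\dim U$ in absolute value.
Hence $|m_i| \leq \dim U + O(1)$.

Let~$b$ be the order of vanishing of~$P$ at $z = 1$.
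Applying $(z\,d/dz)^b$ to~\eqref{Euler} and setting $z = 1$, we obtain $P^{(b)}(1)\tr(\delta \mid U) = \sum_i \pm m_i^bu_i$.
\end{proof}

\subsection{Linear independence.}
We write $V(\lambda)$ for the irreducible representation of highest weight~$\lambda$, and~$v_\lambda$ for a highest weight vector.

\begin{lemma}\label{independence}
Let~$H$ be a simply connected almost simple group over~$\Qbar$, and let $g_1, \ldots, g_r \in H(\Qbar)$ be distinct modulo the centre.
For all but finitely many~$\lambda$, the images of the~$g_i$ in $\End V(\lambda)$ are linearly independent.
\end{lemma}
\begin{proof}
With finitely many exceptions, $\lambda = r\omega + \mu$ for a fundamental weight~$\omega$ and a dominant weight~$\mu$.
The adjoint group of~$H$ is simple, so it acts faithfully on the orbit of the line spanned by~$v_\omega$.
This orbit is an irreducible variety, and so there is $x \in H(\Qbar)$ such that the vectors $g_ixv_\omega$ are pairwise non-proportional.
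Their $r$-th tensor powers are then linearly independent.
The embedding $V(\lambda) \subset V(\omega)^{\otimes r} \otimes V(\mu)$ sends $g_ixv_\lambda$ to $(g_ixv_\omega)^{\otimes r} \otimes g_ixv_\mu$.
Hence the vectors $g_ixv_\lambda$ are linearly independent.
\end{proof}

\subsection{Anticanonical representations.}\label{anticanonical}
Let~$\HH$ be a connected adjoint semisimple group over~$\bQ$, and let~$\mathcal{B}$ be its variety of Borel subgroups.
For $j \geq 1$, the algebraic group $\Aut(\HH)$ acts on the $\bQ$-vector space $H^0(\mathcal{B}, \omega_{\mathcal{B}}^{-j})$, and we define
\[
V_j(\HH) := H^0(\mathcal{B}, \omega_{\mathcal{B}}^{-j}) \otimes_\bQ \Qbar.
\]
By the Borel--Weil theorem, its restriction to~$\HH$ is $V(j\eta)$, where~$\eta$ is the sum of the positive roots.
Its dimension is $(2j+1)^{\dim\mathcal{B}}$, and the multiplication map $V_1(\HH)^{\otimes j} \to V_j(\HH)$ is surjective.
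If~$t$ is a regular element of a maximal torus, then
\begin{equation}\label{Weyl}
\tr(t \mid V_j(\HH)) = \sum_{w \in W}\frac{(w\eta)(t)^j}{\prod_{\alpha > 0}(1-(w\alpha)(t)^{-1})}.
\end{equation}

\section{Morita equivalences.}\label{Morita}

In this section, $\Delta$ is a finitely generated group, and~$\Delta'$ is a group such that the $k$-algebras $k[\Delta]$ and $k[\Delta']$ are Morita equivalent.

\subsection{Spreading out.}
An idempotent is \emph{full} if it generates the unit two-sided ideal.

\begin{lemma}\label{spreading out}
The group~$\Delta'$ is finitely generated.
There are a ring $\cO = \cO_L[1/N]$, with~$L$ a number field, a full idempotent $e \in M_m(\cO[\Delta])$, and an $\cO$-algebra isomorphism
\[
\phi : \cO[\Delta'] \to eM_m(\cO[\Delta])e.
\]
\end{lemma}
\begin{proof}
By Morita's theorem, $e$ and~$\phi$ exist over~$k$. Write $1 = \sum_i x_iey_i$.
Let~$\mathcal{S}$ be a finite set of generators of the ring $M_m(\bZ[\Delta])$.
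Let $R \subset k$ be any subring containing the coefficients of~$e$, the~$x_i$ and the~$y_i$.
Inserting $\sum_i x_iey_i$ on both sides of each letter of a word in~$\mathcal{S}$ shows that the finitely many elements
\begin{equation}\label{generators}
ex_ie, \quad ey_ie, \quad ey_isx_{i'}e \qquad (s \in \mathcal{S})
\end{equation}
generate the $R$-algebra $eM_m(R[\Delta])e$.
Taking $R = k$, we see that $k[\Delta']$ is finitely generated, hence so is~$\Delta'$.

Now choose a finitely generated~$R$ which also contains the coefficients of $\phi(\delta'^{\pm 1})$, for $\delta'$ in a finite generating set of~$\Delta'$, and the coefficients of the preimages of~\eqref{generators}.
Then~$\phi$ restricts to an isomorphism $R[\Delta'] \to eM_m(R[\Delta])e$.
There is a ring homomorphism $R \to \Qbar$, whose image lies in a ring $\cO_L[1/N]$, and we conclude by base change.
\end{proof}

From now on we forget about~$k$.
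The functor $\Phi(U) := eU^m$ is an equivalence from $\Qbar[\Delta]$-modules to $\Qbar[\Delta']$-modules.
Morita's theorem over~$\cO$ shows that it has a quasi-inverse~$\Psi$ of the same form, so that the roles of~$\Delta$ and~$\Delta'$ are symmetric.
We record three properties.
\begin{enumerate}
\item[(M1)] We have $\dim\Phi(U) \leq m\dim U$, and similarly for~$\Psi$.
\item[(M2)] For every $\delta' \in \Delta'$ there is a finitely supported function $a : \Delta \to \cO$ such that $\tr(\delta' \mid \Phi(U)) = \sum_\delta a(\delta)\tr(\delta \mid U)$ for all representations~$U$. Indeed, we can take $\sum_\delta a(\delta)\delta$ to be the sum of the diagonal entries of~$\phi(\delta')$.
\item[(M3)] If a nonzero two-sided ideal $I \subset \Qbar[\Delta]$ annihilates a family of modules~$U_j$, then the ideal $\phi^{-1}(eM_m(I)e)$ annihilates all the $\Phi(U_j)$. It is nonzero because~$e$ is full.
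\end{enumerate}

\subsection{Integral groups.}
The following notions are variants of those in~\cite{Bass, BLMM}.

\begin{defn}
A finitely generated group is \emph{integral} if all its representations are semisimple, and all eigenvalues of its elements in them are algebraic integers.

A \emph{semisimple quotient} of~$\Delta$ is a pair $(\HH, \rho)$, where~$\HH$ is a connected adjoint semisimple $\bQ$-group, and $\rho : \Delta \to \Aut(\HH)(\bQ)$ is a homomorphism such that the Zariski closure of $\rho(\Delta)$ contains~$\HH$.
It is \emph{maximal} if no semisimple quotient has larger dimension.
\end{defn}

By Section~\ref{superrigidity}, the lattice~$\Gamma$ is integral, and its inclusion in $\GG(\bQ)$ is a maximal semisimple quotient.

\begin{lemma}\label{integral groups}
Suppose that~$\Delta$ is integral.
\begin{enumerate}
\item Every finite-dimensional $\bQ[\Delta]$-module contains a $\Delta$-stable lattice.
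\item If~$\CC$ is the Zariski closure of~$\Delta$ in a representation, then~$\CC^\circ$ is semisimple, and~$\Delta$ has a semisimple quotient of dimension at least $\dim\CC$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let~$U_0$ be a finite-dimensional $\bQ[\Delta]$-module.
The image~$A$ of $\bQ[\Delta]$ in $\End U_0$ is semisimple, so the form $\tr(xy)$ is nondegenerate on~$A$.
The image of $\bZ[\Delta]$ pairs integrally with any basis of~$A$ consisting of group elements.
Hence it is a finitely generated abelian group, which proves~(1).

Let~$\CC_0$ be the Zariski closure of~$\Delta$ in $\GL(U_0)$. Then~$\CC_0^\circ$ is reductive.
If it had a nontrivial torus as a quotient, some subgroup~$\Delta_0$ of finite index would have infinite abelianization.
This would give $H^1(\Delta, \Ind_{\Delta_0}^\Delta\Qbar) \neq 0$, contradicting semisimplicity.
So~$\CC_0^\circ$ is semisimple, and its adjoint group is a semisimple quotient, with~$\Delta$ acting by conjugation.
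Now every representation~$U$ is defined over a number field, and by restriction of scalars it is a summand of $U_0 \otimes \Qbar$ for some~$U_0$.
Then~$\CC$ is a quotient of $\CC_{0, \Qbar}$, and~(2) follows.
\end{proof}

\begin{prop}\label{integrality transfers}
If~$\Delta$ is integral, then so is~$\Delta'$.
\end{prop}
\begin{proof}
Semisimplicity follows from~(M1).
Let $\delta' \in \Delta'$, and choose an integer $b \geq 1$ such that the coefficients of $b\phi(\delta')$ are algebraic integers.
Every representation of~$\Delta'$ is a summand of $\Phi(U_0 \otimes \Qbar)$ for some finite-dimensional $\bQ[\Delta]$-module~$U_0$.
By Lemma~\ref{integral groups}(1), it follows that $bx$ is an algebraic integer whenever~$x$ is an eigenvalue of~$\delta'$ in any representation.
Passing to tensor powers, we see that $bx^n$ is an algebraic integer for all $n \geq 1$. Hence so is~$x$.
\end{proof}

\subsection{Virtually neat sequences.}
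\begin{defn}
A sequence $(U_j)_{j \geq 1}$ of representations of~$\Delta$ is \emph{virtually neat} if there is a subgroup $\Delta_0 \subset \Delta$ of finite index such that, for each $\delta \in \Delta_0$, the eigenvalues of~$\delta$ on all the~$U_j$ together generate a torsion-free subgroup of~$\Qbar^\times$.
\end{defn}

\begin{lemma}\label{neatness}
Suppose that~$\Delta$ is integral, and let $(\HH, \rho)$ be a semisimple quotient of~$\Delta$.
Then the sequence $\Phi(V_j(\HH))$ is virtually neat.
\end{lemma}
\begin{proof}
Let~$N_1$ be a $\Delta$-stable lattice in the $\bQ$-form of $V_1(\HH)$, and let~$N_j$ be the image of $N_1^{\otimes j}$ in $V_j(\HH)$.
Choose an odd prime~$p$ that is not invertible in~$\cO$, and let~$Q$ be the image of~$\Delta$ in $\GL(N_1/p)$.
Then~$\Delta$ acts on every $N_j/p$ through~$Q$.

The projective $\cO$-module $N_j' := e(N_j \otimes \cO)^m$ is a $\Delta'$-stable $\cO$-form of $\Phi(V_j(\HH))$.
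For every~$j$, the action of~$\Delta'$ on $N_j'/p$ factors through the homomorphism
\[
\Delta' \to \bigl(eM_m((\cO/p)[Q])e\bigr)^\times,
\]
whose kernel~$\Delta_0'$ has finite index.
Fix a $p$-adic absolute value on~$\Qbar$.
The eigenvalues of elements of~$\Delta_0'$ on the~$N_j'$ lie in the group $\{x : |x-1| \leq |p|\}$, which is torsion-free because~$p$ is odd.
\end{proof}

\begin{lemma}\label{common closure}
Suppose that~$\Delta$ is integral and has a maximal semisimple quotient $(\HH, \rho)$.
Let $(U_j)$ be a virtually neat sequence of representations of~$\Delta$.
Then there are a linear algebraic group~$\DD$ over~$\Qbar$ and a homomorphism $\Delta \to \DD(\Qbar)$ with Zariski dense image, such that:
\begin{enumerate}
\item every~$U_j$ extends to an algebraic representation of~$\DD$; and
\item $\rho$ extends to a morphism $\DD \to \Aut(\HH)_{\Qbar}$ with finite kernel.
\end{enumerate}
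\end{lemma}
\begin{proof}
Let~$\CC_j$ be the Zariski closure of~$\Delta$ in $\GL(U_1 \oplus \cdots \oplus U_j)$.
By Lemma~\ref{integral groups}(2), $\CC_j^\circ$ is semisimple of dimension at most $\dim\HH$.
An element whose eigenvalues generate a torsion-free group generates a subgroup with connected Zariski closure.
Hence~$\Delta_0$ maps into~$\CC_j^\circ$, and $|\pi_0(\CC_j)| \leq [\Delta : \Delta_0]$.

Consider the surjections $\CC_{j+1} \to \CC_j$.
For large~$j$, they are bijective on~$\pi_0$ and are isogenies on identity components.
These isogenies are eventually isomorphisms, since the fundamental group of a semisimple group is finite.
So the sequence~$\CC_j$ stabilizes to a group~$\CC$.
Let~$\DD$ be the Zariski closure of~$\Delta$ in $\Aut(\HH)_{\Qbar} \times \CC$.
Then~(1) is clear, and~(2) holds because $\dim\DD \leq \dim\HH$, again by Lemma~\ref{integral groups}(2).
\end{proof}

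\section{Maximal tori.}

\subsection{Generic elements.}
Let~$\Delta$ be an integral group, let $(\HH, \rho)$ be a semisimple quotient, and let~$L$ be a number field that splits~$\HH$.

\begin{defn}
An element $t \in \rho(\Delta) \cap \HH(\bQ)$ is \emph{$L$-generic} if it generates a Zariski dense subgroup of a maximal torus $\mathbf{T}_t \subset \HH$, and the image of~$\Gal_L$ in $\Aut X^*(\mathbf{T}_t)$ is the whole Weyl group.
\end{defn}

The next lemma and its proof are an adaptation of~\cite{PR03}.

\begin{lemma}\label{generic elements}
For every finite set~$\Sigma$ of places of~$\bQ$, there is an $L$-generic element~$t$ such that~$\mathbf{T}_t$ is maximally split at all places in~$\Sigma$.
\end{lemma}
\begin{proof}
Choose a $\Delta$-stable lattice in $\Lie\HH$, and let $N \subset \rho(\Delta) \cap \HH(\bQ)$ be the subgroup acting trivially on it modulo~$3$.
It is Zariski dense in~$\HH$, and the eigenvalues of any of its elements on $\Lie\HH$ generate a torsion-free group.

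Let~$W$ be the Weyl group of a split maximal torus of~$\HH_L$.
For each conjugacy class of~$W$, choose a different prime $p \notin \Sigma$, an embedding $L \to \bQ_p$, and an unramified maximal torus $T_p \subset \HH_{\bQ_p}$ on which Frobenius acts through that class.
For each prime $p \in \Sigma$, choose a maximally split maximal torus $T_p \subset \HH_{\bQ_p}$.
Let~$P$ be the finite set of all these primes.
For $p \in P$, the set~$\Omega_p$ of $\HH(\bQ_p)$-conjugates of regular elements of $T_p(\bQ_p)$ is open, and its closure contains~$1$.

The closure~$\overline N$ of~$N$ in $\prod_{p \in P}\HH(\bQ_p)$ is compact, and we claim that it is open.
The Lie algebra of its projection to $\HH(\bQ_p)$ is an ideal, by Zariski density.
This ideal has nonzero image in every $\bQ_p$-simple factor, since~$N$ has infinite image there.
So each projection is open.
The intersection of~$\overline N$ with a product of open pro-$p$ subgroups is pronilpotent, hence it is the product of its projections. This proves the claim.
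It follows that $\prod_p\Omega_p$ contains a coset $N_1g$, where $g \in N$ and $N_1 \subset N$ has finite index.

By~\cite[Theorem~6.8]{AMS}, every translate in $\HH(\bR)$ of the Zariski dense group~$N_1$ contains an $\bR$-regular element.
This is an element whose hyperbolic part has the same centralizer as a maximal $\bR$-split torus.
Let $t \in N_1g$ be such an element.
It is regular semisimple, and we let~$\mathbf{T}$ be its connected centralizer.
Then~$\mathbf{T}$ is maximally split at~$\infty$, and it is conjugate to~$T_p$ over~$\bQ_p$ for all $p \in P$.
The image of~$\Gal_L$ in the Weyl group of~$\mathbf{T}$ thus meets every conjugacy class, and so it is the whole group.

Finally, consider the kernel of the evaluation map $X^*(\mathbf{T}) \to \Qbar^\times$ at~$t$.
It is Galois-stable, hence stable under the Weyl group.
It is saturated, because $X^*(\mathbf{T})$ is spanned by the roots and $t \in N$.
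If it contained a nonzero character~$\chi$, it would contain a nonzero multiple $\chi - s_\alpha\chi$ of some root~$\alpha$, and so it would contain~$\alpha$.
This is impossible because~$t$ is regular. So~$t$ generates a Zariski dense subgroup of~$\mathbf{T}$.
\end{proof}

\subsection{Transfer of tori.}
The following proposition is the main step in the proof of Theorem~\ref{main theorem}.

\begin{prop}\label{transfer}
Let $\Delta, \Delta'$ be integral groups with Morita equivalent group algebras.
Let $(\HH, \rho)$ be a semisimple quotient of~$\Delta$, and let $(\HH', \rho')$ be a maximal semisimple quotient of~$\Delta'$.
For every $L$-generic element $t \in \rho(\Delta)$, there are a maximal $\bQ$-torus $\mathbf{T}' \subset \HH'$ and a $\Gal_\bQ$-equivariant injection
\[
X^*(\mathbf{T}_t)_\bQ \to X^*(\mathbf{T}')_\bQ.
\]
\end{prop}
\begin{proof}
Put $U_j := \Phi(V_j(\HH))$.
These are irreducible representations of~$\Delta'$, and their dimension is bounded by a polynomial in~$j$, by~(M1).
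By Lemmas~\ref{neatness} and~\ref{common closure}, they are algebraic representations of a single group~$\DD$ such that $\DD^\circ \to \HH'_{\Qbar}$ is an isogeny.

Since $V_j(\HH) \cong \Psi(U_j)$, property~(M2) for~$\Psi$ gives a finitely supported function $a : \Delta' \to \Qbar$ such that
\[
\tr(t \mid V_j(\HH)) = \sum_{\delta'}a(\delta')\tr(\delta' \mid U_j) \quad \text{for all } j.
\]
We expand the left-hand side by~\eqref{Weyl}, and the right-hand side by Lemma~\ref{character formula}.
The characters $w\eta$ are pairwise distinct, and~$t$ generates a Zariski dense subgroup of~$\mathbf{T}_t$.
So no ratio of two of the numbers $(w\eta)(t)$ is a root of unity.
Lemma~\ref{unit equation} now shows that $\eta(t) \in E(\delta')_\bQ$ for some $\delta' \in \Delta'$.

Replacing~$\delta'$ by a power does not change $E(\delta')_\bQ$, so we may assume that~$\delta'$ maps to~$\DD^\circ$.
The semisimple part of $\rho'(\delta')$ lies in $\HH'(\bQ)$, and we choose a maximal $\bQ$-torus~$\mathbf{T}'$ containing it.
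Evaluation at this element and at~$t$ defines $\Gal_\bQ$-equivariant maps
\[
\mathrm{ev}' : X^*(\mathbf{T}')_\bQ \to (\Qbar^\times)_\bQ, \qquad \mathrm{ev} : X^*(\mathbf{T}_t)_\bQ \to (\Qbar^\times)_\bQ.
\]
The map~$\mathrm{ev}$ is injective, and the image of~$\mathrm{ev}'$ is $E(\delta')_\bQ$.
This image contains $\mathrm{ev}(\eta)$ and is Galois-stable, so it contains $\mathrm{ev}(w\eta)$ for all $w \in W$.
The $w\eta$ span $X^*(\mathbf{T}_t)_\bQ$, because $\eta - s_\alpha\eta = 2\alpha$ for every simple root~$\alpha$.
Thus $X^*(\mathbf{T}_t)_\bQ$ is a subquotient of the semisimple Galois module $X^*(\mathbf{T}')_\bQ$, which proves the proposition.
\end{proof}

\subsection{Similar groups.}
\begin{defn}
An absolutely simple adjoint $F$-group~$H$ is \emph{similar} to~$G$ if, for every finite set~$\Sigma$ of places of~$F$, there are maximal $F$-tori $S \subset H$ and $T \subset G$, both maximally split at all places in~$\Sigma$, and a $\Gal_F$-equivariant isomorphism
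\[
\iota : X^*(S)_\bQ \to X^*(T)_\bQ
\]
that carries the Weyl group of~$H$ onto the Weyl group of~$G$.
\end{defn}

The arguments in the next lemma are those used for weakly commensurable groups in~\cite{PR09, GR}.

\begin{lemma}\label{similar groups}
Let~$H$ be similar to~$G$.
\begin{enumerate}
\item Either~$G$ and~$H$ have the same type, or their types are~$B_n$ and~$C_n$, in some order, with $n \geq 3$.
\item In the first case, $G_{F_v} \cong H_{F_v}$ for all infinite places~$v$. If moreover the Dynkin diagram has no symmetries, then $G \cong H$.
\item In the second case, $G$ and~$H$ are both split or both anisotropic at each real place.
\item There are only finitely many possibilities for~$H$, up to isomorphism.
\end{enumerate}
In particular, the symmetric spaces of $\Res_{F/\bQ}G$ and $\Res_{F/\bQ}H$ have the same dimension.
\end{lemma}
\begin{proof}
The map~$\iota$ matches the reflections in the two Weyl groups, so it sends each root to a multiple of a root. This proves~(1).
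Note also that~$G$ and~$H$ have the same rank over every completion of~$F$.

Suppose that the types agree.
If they are simply laced, all roots are conjugate, and so a multiple of~$\iota$ is a Galois-equivariant isomorphism of root systems.
The Tits index over~$F_v$ is determined by the root system of a maximally split torus with its Galois action, and over~$\bR$ it determines the adjoint group.
If the diagram has no symmetries, which covers all the remaining types, then the tables in~\cite{Tits} show that an adjoint group over a local field is determined by its type and its rank.
In this case~$H$ is an inner form of~$G$, and the Hasse principle for adjoint groups~\cite[Theorem~6.22]{PlR} gives $G \cong H$. This proves~(2).

In the situation of~(3), the reflections in the coordinate hyperplanes form the only conjugacy class of~$n$ reflections.
So~$\iota$ is a multiple of a signed permutation in the standard coordinates.
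For a real form of type~$B_n$, complex conjugation acts diagonally on the characters of a maximally split torus.
For $\Sp(r, n-r)$ with $0 < r < n$, it exchanges two coordinate axes.
Hence the group of type~$C_n$ is split or anisotropic, and~(3) follows from the equality of ranks.

An element of~$\Gal_F$ acts trivially on the Dynkin diagram if and only if it acts on characters through the Weyl group.
So~$G$ and~$H$ become inner forms of split groups over the same extension of~$F$, which leaves finitely many choices for the quasi-split inner form~$H^*$ of~$H$.
For $v \in \Sigma$, the group~$H$ is quasi-split at~$v$ if and only if every root is nonzero in the coinvariants of $X^*(S)_\bQ$ under a decomposition group at~$v$.
It follows that~$G$ and~$H$ are quasi-split at the same places.
By~\cite[Th\'eor\`eme~7.1]{BS}, only finitely many classes in $H^1(F, H^*)$ are locally trivial outside a given finite set of places, and this proves~(4).

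The last assertion follows from~(2) and~(3), since groups of types~$B_n$ and~$C_n$ have the same rank and the same number of roots.
\end{proof}

\section{Applications to lattices.}

Let~$\Lambda$ be a group such that $k[\Lambda]$ is Morita equivalent to $k[\Gamma]$.
By Lemma~\ref{spreading out} and Proposition~\ref{integrality transfers}, it is finitely generated and integral.
We use the notation of Section~\ref{Morita} with $(\Delta, \Delta') = (\Gamma, \Lambda)$.

\subsection{An arithmetic embedding.}
Cocompactness is not needed for the following result.

\begin{thm}\label{embedding theorem}
There are an $F$-group~$H$ similar to~$G$ and a semisimple quotient $(\HH, \rho)$ of~$\Lambda$, with $\HH = \Res_{F/\bQ}H$, such that~$\rho$ is injective and $\rho(\Lambda)$ is contained in an arithmetic subgroup of $\Aut(\HH)(\bQ)$.
\end{thm}
\begin{proof}
By Lemma~\ref{generic elements} and Proposition~\ref{transfer}, the absolute rank of any semisimple quotient of~$\Lambda$ is at most that of~$\GG$.
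Hence~$\Lambda$ has a maximal semisimple quotient $(\HH, \rho)$.
We can now apply Proposition~\ref{transfer} in both directions.
It follows that~$\GG$ and~$\HH$ have the same absolute rank, and that all the injections it provides are isomorphisms.
By Lemma~\ref{integral groups}(1), $\rho(\Lambda)$ lies in the stabilizer of a lattice in $\Lie\HH$, which is an arithmetic group.

We next identify~$\HH$.
Let~$L$ split both~$\GG$ and~$\HH$, and let~$\Sigma$ be a finite set of places of~$\bQ$.
Choose $t \in \rho(\Lambda)$ as in Lemma~\ref{generic elements}, and let
\[
\iota : X^*(\mathbf{T}_t)_\bQ \to X^*(\mathbf{T})_\bQ, \qquad \mathbf{T} \subset \GG,
\]
be given by Proposition~\ref{transfer}.
The group~$\Gal_L$ acts on the source through the whole Weyl group of~$\HH$, and on the target through a subgroup of the Weyl group of~$\GG$.
So~$\iota$ embeds the first Weyl group in the second.
By symmetry they have the same order, and therefore~$\iota$ identifies them.

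The simple factors over~$\Qbar$ correspond to the irreducible summands of the reflection representation, which are pairwise non-isomorphic.
So~$\iota$ induces a Galois-equivariant bijection between the simple factors of~$\HH$ and those of~$\GG$.
Thus $\HH = \Res_{F'/\bQ}H'$ for an absolutely simple group~$H'$, and~$\iota$ determines an isomorphism $\sigma : F' \to F$.
Put $H := H' \times_{F', \sigma} F$, and write $\mathbf{T}_t = \Res_{F/\bQ}S$ and $\mathbf{T} = \Res_{F/\bQ}T$.
Then~$\iota$ restricts to a $\Gal_F$-equivariant isomorphism $X^*(S)_\bQ \to X^*(T)_\bQ$ matching the Weyl groups.
For every place~$v$ of~$F$ above a place $p \in \Sigma$, possibly infinite, we have
\begin{equation}\label{ranks}
\rk_{F_v}H = \rk_{F_v}S = \rk_{F_v}T \leq \rk_{F_v}G.
\end{equation}
Summing over $v \mid p$ gives $\rk_{\bQ_p}\HH \leq \rk_{\bQ_p}\GG$, and the opposite inequality holds by symmetry.
So~\eqref{ranks} is an equality, and~$T$ is maximally split at~$v$.
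There are finitely many possibilities for~$\sigma$, so one of them occurs for arbitrarily large sets~$\Sigma$.
The corresponding group~$H$ is similar to~$G$.

It remains to show that~$\rho$ is injective.
Suppose that $\ell \neq 1$ lies in its kernel, so that $\ell - 1$ annihilates every $V_j(\HH)$.
By~(M3), there is a nonzero element $x = \sum_{i=1}^r a_i\gamma_i$ of $\Qbar[\Gamma]$, with the~$\gamma_i$ distinct, which annihilates every $U_j := \Psi(V_j(\HH))$.
The~$U_j$ are irreducible, and their dimension tends to infinity by~(M1).
By Lemmas~\ref{neatness} and~\ref{common closure}, they are algebraic representations of a group~$\DD$ that surjects onto~$\GG_{\Qbar}$ with finite kernel~$Z$.
The group~$Z$ centralizes~$\DD^\circ$, and so~$\DD$ is a quotient of
\[
Z \times \prod_{\tau : F \to \Qbar}\widetilde G_\tau,
\]
where~$\widetilde G_\tau$ is the simply connected cover of $G \times_{F, \tau}\Qbar$.
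Accordingly, we can write $U_j = W_j \otimes \bigotimes_\tau V(\lambda_{j, \tau})$ with $\dim W_j \leq |Z|$.
There is some~$\tau$ for which the weights $\lambda_{j, \tau}$ take infinitely many values.
Since $\Gamma \subset G(F)$, the $\tau$-components of lifts of $\gamma_1, \ldots, \gamma_r$ are distinct modulo the centre.
By Lemma~\ref{independence}, they are linearly independent on $V(\lambda_{j, \tau})$ for some~$j$.
Linearly independent operators remain so after tensoring each with a nonzero operator.
Hence~$x$ does not annihilate~$U_j$, a contradiction.
\end{proof}

Let~$Y$ be the symmetric space of $\HH(\bR)$.
The group $\Aut(\HH)(\bR)$ acts properly and isometrically on~$Y$.
Its subgroup $\Aut(\HH)(\bQ)$ acts faithfully: an element acting trivially fixes a simple ideal of $\Lie\HH_{\Qbar}$ pointwise, and so it fixes all the Galois conjugates of this ideal.
Thus Theorem~\ref{embedding theorem} realizes~$\Lambda$ as a discrete subgroup of $\Isom(Y)$.

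\subsection{The cocompact case.}
\begin{thm}\label{precise theorem}
Suppose that~$\Gamma$ is cocompact.
\begin{enumerate}
\item The group $\rho(\Lambda)$ is an arithmetic subgroup of $\Aut(\HH)(\bQ)$, and it is an irreducible cocompact lattice in $\Isom(Y)$.
\item If~$G$ and~$H$ have different types, then~$\cG$ is a power of $\SO_{2n+1}(\bC)$ or of $\PSp_{2n}(\bC)$ with $n \geq 3$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $d := \dim X$, which equals $\dim Y$ by Lemma~\ref{similar groups}.
Since~$\Gamma$ is cocompact and preserves the orientation of~$X$, we have $H^d(\Gamma, \Qbar) \neq 0$.
Let $U := \Phi(\Qbar)$. Then
\[
H^d(\Lambda, \End U) = \Ext^d_{\Qbar[\Lambda]}(U, U) \cong \Ext^d_{\Qbar[\Gamma]}(\Qbar, \Qbar) \neq 0.
\]
Let $\Lambda_0 \subset \Lambda$ be torsion-free of finite index.
Restriction to~$\Lambda_0$ is injective on cohomology, and so the connected aspherical $d$-manifold $\Lambda_0\backslash Y$ carries a local system with nonzero cohomology in degree~$d$.
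It must therefore be compact.
Hence~$\Lambda$ is a cocompact lattice, and it has finite index in the discrete group provided by Theorem~\ref{embedding theorem}.
It is irreducible because~$\HH$ is $\bQ$-simple. This proves~(1).

For~(2), by Lemma~\ref{similar groups} it is enough to rule out that~$G$ and~$H$ have types~$B_n$ and~$C_n$ in some order, with $n \geq 3$, and are both split at some real place.
Suppose that this happens, and write $\{\Gamma, \Lambda\} = \{\Delta_B, \Delta_C\}$ according to type.
The symmetric space of~$\Delta_C$ has a Siegel upper half-space as a factor.
Its K\"ahler form is harmonic, so $H^2(\Delta_0, \Qbar) \neq 0$ for some subgroup $\Delta_0 \subset \Delta_C$ of finite index.
By Shapiro's lemma, there is a nonzero $\Ext^2$ between two representations of~$\Delta_C$.
The same is then true for~$\Delta_B$, and so $H^2(\Delta_B, V) \neq 0$ for some representation~$V$.

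Let~$\mathbf{B}$ be the simply connected cover of whichever of $\GG, \HH$ has type~$B_n$.
By part~(1), statement~(S) applies to a subgroup of finite index in~$\Delta_B$.
We obtain a torsion-free cocompact lattice $\Delta_1 \subset \mathbf{B}(\bR)$ and an algebraic representation~$V$ of~$\mathbf{B}$ with $H^2(\Delta_1, V) \neq 0$.
By Matsushima's formula, $H^2(\Delta_1, V_\bC)$ is a sum of groups $H^2(\mathfrak{g}, K; \pi \otimes V_\bC)$, for irreducible unitary representations~$\pi$ of $\mathbf{B}(\bR)$.
For a noncompact simple factor and a nontrivial~$\pi$, relative Lie algebra cohomology vanishes in degrees below the real rank; see~\cite[Chapters~V and~VII]{BW} for these two facts.
All the noncompact factors have real rank $n \geq 3$, by Lemma~\ref{similar groups}(3).
By the K\"unneth formula, only those~$\pi$ which are trivial on all of them can contribute.
So $H^2(\Delta_1, V_\bC)$ is a sum of copies of the second cohomology of the compact dual.
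The compact dual is a product of copies of $\mathrm{Spin}(2n+1)$ and of the Grassmannian of oriented $n$-planes in $\bR^{2n+1}$.
Its second Betti number is zero, and this contradiction proves~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
By Assumption~(3) and Theorem~\ref{precise theorem}(2), the groups~$G$ and~$H$ have the same type.
So $Y \cong X$ by Lemma~\ref{similar groups}(2), and~$\Lambda$ is an irreducible cocompact lattice in $\Isom(X)$ by Theorem~\ref{precise theorem}(1).
Since~$\Lambda$ is arithmetic, its commensurability class depends only on~$H$.
The remaining assertions are therefore parts~(4) and~(2) of Lemma~\ref{similar groups}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite to one}]
Since $\chi(\Gamma) \neq 0$, no simple factor of~$\cG$ is a complex group, and so Theorem~\ref{main theorem} applies.
A triangulation of $\Gamma\backslash X$ gives a finite free resolution of the trivial $k[\Gamma]$-module, whose ranks have alternating sum $\chi(\Gamma)$.
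An isomorphism $k[\Lambda] \cong k[\Gamma]$ turns it into a free resolution of a character of~$\Lambda$, which we can twist to the trivial character.
Restricting to a torsion-free subgroup~$\Lambda_0$ of finite index, we find that $\chi(\Lambda_0) = [\Lambda : \Lambda_0]\chi(\Gamma)$.
By the Gauss--Bonnet theorem, $\Lambda$ and~$\Gamma$ have the same covolume.

The arithmetic lattice $\Lambda \cap \cG$ therefore has bounded covolume, and so it lies in one of finitely many conjugacy classes, by~\cite{Borel, BP}.
It has finite index in its normalizer in $\Isom(X)$, and this normalizer contains~$\Lambda$.
This leaves finitely many possibilities for~$\Lambda$.
\end{proof}

\begin{thebibliography}{BLMM02}

\bibitem[AMS95]{AMS} H.~Abels, G.~A.~Margulis and G.~A.~Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. \textbf{91} (1995).

\bibitem[Aka12]{Aka} M.~Aka, \emph{Profinite completions and Kazhdan's property (T)}, Groups Geom. Dyn. \textbf{6} (2012).

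\bibitem[Bas80]{Bass} H.~Bass, \emph{Groups of integral representation type}, Pacific J. Math. \textbf{86} (1980).

\bibitem[BLMM02]{BLMM} H.~Bass, A.~Lubotzky, A.~R.~Magid and S.~Mozes, \emph{The proalgebraic completion of rigid groups}, Geom. Dedicata \textbf{95} (2002).

\bibitem[Bor81]{Borel} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{8} (1981).

\bibitem[BP89]{BP} A.~Borel and G.~Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989).

\bibitem[BS64]{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964).

\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

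\bibitem[CIOS23]{CIOS} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: $W^*$-superrigidity}, Ann. of Math. \textbf{198} (2023).

\bibitem[Con82]{Connes} A.~Connes, \emph{Classification des facteurs}, Proc. Sympos. Pure Math. \textbf{38}, Part~2, Amer. Math. Soc., 1982.

\bibitem[Cor92]{Corlette} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992).

\bibitem[CH89]{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem[Del97]{Delzant} T.~Delzant, \emph{Sur l'anneau d'un groupe hyperbolique}, C. R. Acad. Sci. Paris S\'er. I \textbf{324} (1997).

\bibitem[DH20]{DH} B.~Deroin and S.~Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

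\bibitem[Eve84]{Evertse} J.-H.~Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984).

\bibitem[Fur99]{Furman} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999).

\bibitem[Gar23]{Gardam} G.~Gardam, \emph{Non-trivial units of complex group rings}, arXiv:2312.05240.

\bibitem[GR13]{GR} S.~Garibaldi and A.~S.~Rapinchuk, \emph{Weakly commensurable $S$-arithmetic subgroups in almost simple algebraic groups of types B and C}, Algebra Number Theory \textbf{7} (2013).

\bibitem[GS92]{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[Hig40]{Higman} G.~Higman, \emph{Units in group rings}, D.Phil. thesis, University of Oxford, 1940.

\bibitem[IPV13]{IPV} A.~Ioana, S.~Popa and S.~Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

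\bibitem[KL97]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997).

\bibitem[Kos61]{Kostant} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

\bibitem[Lau84]{Laurent} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984).

\bibitem[Mar91]{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mor15]{Morris} D.~W.~Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem[PlR94]{PlR} V.~Platonov and A.~S.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PR03]{PR03} G.~Prasad and A.~S.~Rapinchuk, \emph{Existence of irreducible $\mathbb{R}$-regular elements in Zariski-dense subgroups}, Math. Res. Lett. \textbf{10} (2003).

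\bibitem[PR09]{PR09} G.~Prasad and A.~S.~Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES \textbf{109} (2009).

\bibitem[Ste68]{Steinberg} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Tit66]{Tits} J.~Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9}, Amer. Math. Soc., 1966.

\end{thebibliography}

\end{document}
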